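\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\al}{\alpha}
\newcommand{\gam}{\gamma}
\newcommand{\Gam}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\Del}{\Delta}
\newcommand{\Lam}{\Lambda}
\newcommand{\sig}{\sigma}
\newcommand{\Sig}{\Sigma}
\newcommand{\wt}{\widetilde}

\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Int}{Int}
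\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\newenvironment{pf}{\begin{proof}}{\end{proof}}

\title{Infinitely many hyperbolic groups\\ with the same profinite completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct infinitely many torsion-free, residually finite, Gromov hyperbolic groups that have the same profinite completion and are pairwise not quasi-isometric. The construction applies an automorphism of $\bbC$ to a configuration of totally geodesic subvarieties of arithmetic ball quotients.
\end{abstract}

\section{Introduction}\label{sec:Intro}

The \emph{genus} of a finitely generated residually finite group $\Gam$ is the set of isomorphism classes of finitely generated residually finite groups with profinite completion $\hat{\Gam}$. Profinite rigidity means that the genus has one element; see Reid's surveys \cite{ReidStA, ReidICM}. When rigidity fails in a class of groups, the next question is whether finite quotients determine a group in that class up to finitely many possibilities.

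Often they do. This holds for virtually polycyclic groups by Grunewald, Pickel, and Segal \cite{GPS}, and for higher rank arithmetic groups with the congruence subgroup property by Aka \cite{Aka}. Liu proved it for fundamental groups of finite volume hyperbolic $3$-manifolds \cite{Liu}, and lattices in $\PSL_2(\bbC)$ are now known to be distinguished from one another by their finite quotients \cite{Xu, Hou}. In the other direction, Bridson used fiber products to build infinitely many finitely presented groups in one genus \cite{Bridson}, and Vankov recently found uncountably many quasi-isometry classes of groups of type $FP$ in one genus \cite{Vankov}. These constructions do not produce hyperbolic groups.

Answering questions of Reid, Stover \cite{Stover} showed that for each $m$ there are $m$ nonisomorphic torsion-free hyperbolic groups with the same profinite completion. His examples are cocompact lattices in $\PU(n,1)$. They are the fundamental groups of the Galois conjugates of one variety, so each family is necessarily finite. To our knowledge, no infinite family of residually finite hyperbolic groups with a common profinite completion was known. We show that finiteness fails for hyperbolic groups, even up to quasi-isometry.

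\begin{thm}\label{thm:Main}
There are infinitely many torsion-free, residually finite, Gromov hyperbolic groups that are pairwise not quasi-isometric and whose profinite completions are all isomorphic.
\end{thm}

Residual finiteness is essential to the statement. A hyperbolic group that is not residually finite was recently constructed in \cite{OpenAI}. By \cite{KapovichWise} there is then a nontrivial hyperbolic group with no nontrivial finite quotient, and taking a free product with it changes no profinite completion. We do not use these results, and each of our groups embeds in the common completion.

The examples have the form
\[
\Del_k = \big\langle\, L,\, x,\, y \ \big|\ [x,y] = a^{2^k} \,\big\rangle,
\]
where $L$ and $a$ come from the following theorem.

\begin{thm}\label{thm:Square}
There is a torsion-free, residually finite, hyperbolic group $L$ with an element $a \neq 1$ that is conjugate to $a^2$ in every finite quotient of $L$.
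\end{thm}

The use of such a conjugacy to constrain finite quotients goes back to Higman \cite{Higman}. It cannot hold in the hyperbolic group $L$ itself, so it must be forced on the finite quotients by other means. We obtain $L$ as an HNN extension of a complex hyperbolic group.

\begin{thm}\label{thm:Convex}
For some $n$ there are a torsion-free cocompact arithmetic lattice $\Lam < \PU(n,1)$ that is residually a finite $3$-group, a convex cocompact subgroup $P < \Lam$, and nontrivial elements $a, d \in P$ such that
\begin{enumerate}
\item neither $a$ nor $d$ is a proper power in $P$;
\item $a$ is conjugate to $d^2$ in $\Lam$;
\item $a$ is conjugate to $d^2$ in every finite quotient of $P$.
\end{enumerate}
\end{thm}

Note that (3) concerns all finite quotients of $P$, including those that do not extend to $\Lam$. Our starting point is Serre's observation \cite{Serre} that an automorphism of $\bbC$ preserves the finite covers of a variety but can change its fundamental group. Milne and Suh \cite{MilneSuh} applied this to Shimura varieties of higher rank, and Stover \cite{Stover} to ball quotients. We apply it to a space $Z$ glued together from totally geodesic subvarieties of ball quotients.

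The space $Z$ is built to contain a homotopy between two maps from an algebraic curve. After Galois conjugation, the two maps still have isomorphic pullbacks of every finite cover, which gives (3). The geometry, however, changes completely. At deep congruence level, conjugation moves subvarieties with no common point far apart. The conjugate of $Z$ therefore carries a convex cocompact group, and we retain enough control of this group to prove (1).

In \S\ref{sec:Prelim} we recall the conjugation theorem for Shimura varieties and prove the separation statement just described. We prove Theorem \ref{thm:Convex} in \S\ref{sec:Convex}, and deduce Theorems \ref{thm:Main} and \ref{thm:Square} in \S\ref{sec:Ex}.

\section{Preliminaries}\label{sec:Prelim}

Let $F = \bbQ(\sqrt{2}) \subset \bbR$, let $E = F(i) \subset \bbC$, and let $\calO$ be the ring of integers of $E$. Write $\nu_0$ for the inclusion of $F$ in $\bbR$, $\nu_1$ for the other real embedding, and $\bbA$ for the finite adeles of $F$. Give $V = E^{n+1}$ the hermitian form
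\[
h = \mathrm{diag}(-1-\sqrt{2}, 1, \dots, 1),
\]
linear in the first variable. This form is unimodular on $\calO^{n+1}$, has signature $(n,1)$ at $\nu_0$, and is positive definite at $\nu_1$. In particular, every subspace of $V$ is nondegenerate. The words positive and negative will refer to $\nu_0$. Let $G = \SU(h)$, and let $\bbB$ be the ball of negative lines in $V \otimes_E \bbC$.

A \emph{level} is a positive multiple of $3$. A statement holds for \emph{sufficiently divisible} $N$ if it holds for all multiples of some level. For a level $N$, let $K(N) < G(\bbA)$ and $\Gam(N) = G(F) \cap K(N)$ be the principal congruence subgroups. By Minkowski's lemma $\Gam(3)$ is torsion-free. It acts freely and cocompactly on $\bbB$, so $X(N) = \Gam(N) \backslash \bbB$ is a smooth projective variety. More generally, write $X_K = (G(F) \cap K) \backslash \bbB$ for an open subgroup $K \le K(3)$. Strong approximation gives
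\[
S = \varprojlim_K X_K = G(F) \backslash \big( \bbB \times G(\bbA) \big),
\]
and $G(\bbA)$ acts on $S$ on the right.

Fix $\tau \in \Aut(\bbC)$ with $\tau(\sqrt{2}) = -\sqrt{2}$. We need the following case of Langlands' conjecture on conjugates of Shimura varieties. The equivariant isomorphism is \cite[Thm.\ 1.1]{Milne}, and the description of the conjugate group over $F$ is \cite[Thm.\ 1.3, Rem.\ 1.6]{MilneSuh}.

\begin{thm}\label{thm:Conj}
There is a simply connected $F$-group $G'$ that is compact at $\nu_0$ and isomorphic to $\SU(n,1)$ at $\nu_1$, together with an isomorphism of $\bbA$-group schemes $\iota : G_\bbA \to G'_\bbA$, for which the following holds. Let $\bbB'$ be the ball associated with $G'$. Then there is an isomorphism of pro-varieties
\[
\tau S \cong S' = G'(F) \backslash \big( \bbB' \times G'(\bbA) \big)
\]
carrying the action of each $u \in G(\bbA)$ to that of $\iota(u)$.
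\end{thm}

In particular, $y \mapsto [y,1]$ identifies $\bbB'$ with the universal cover of every $\tau X(N)$. The lattice
\[
\Gam' = \pi_1(\tau X(3)) = G'(F) \cap \iota K(3)
\]
is torsion-free and residually a finite $3$-group, because it embeds in the component of $K(3)$ at $3$, which is a torsion-free pro-$3$ group.

Call a proper subspace $W \subset V$ \emph{indefinite} if it contains a negative vector. It determines a \emph{subball} $\bbB_W \subset \bbB$, by which we mean a complete totally geodesic complex submanifold. The stabilizer $\Gam_W$ of $W$ in $\Gam(3)$ acts cocompactly on $\bbB_W$. It acts on the totally definite space $W^\perp$ through a finite group, hence trivially by Minkowski's lemma. Let $X_W(N) \subset X(N)$ be the image of $\bbB_W$.

Let $r_W$ be the isometry of $V$ equal to $1$ on $W$ and $-1$ on $W^\perp$. Conjugation by $r_W$ is an $F$-automorphism $\theta_W$ of $G$, and
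\[
\rho_W [y, u] = [r_W y,\, \theta_W(u)]
\]
defines an involution of $S$. The $\theta_W$-stable subgroups $K \le K(3)$ are cofinal. For each of them, $\rho_W$ induces an algebraic involution of $X_K$, and the image of $\bbB_W$ is a connected component of its fixed locus. The conjugate of this component is a component of the fixed locus of a holomorphic involution of $\tau X_K$, so it is totally geodesic.

It follows that the preimage of $\tau X_W(N)$ in $\bbB'$ is the union of one $\pi_1(\tau X(N))$-orbit of subballs, each of the same dimension as $\bbB_W$ and with cocompact stabilizer. We call these the \emph{$W$-balls of level $N$}. They are among the $W$-balls of level $3$, which form a locally finite $\Gam'$-invariant family.

\begin{lem}\label{lem:Coarse}
Let $B_1, \dots, B_r \subset \bbB'$ be subballs with cocompact stabilizers in $\Gam'$. If for some $D$ the set of points within distance $D$ of every $B_j$ is unbounded, then $B_1 \cap \dots \cap B_r \neq \emptyset$.
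\end{lem}

\begin{pf}
Take a sequence of such points $p_m$ tending to infinity, and choose $\gam_m \in \Gam'$ moving $p_m$ into a fixed compact set. By local finiteness, the tuples $(\gam_m B_1, \dots, \gam_m B_r)$ take finitely many values. Hence some nontrivial element of $\Gam'$ stabilizes every $B_j$. It is loxodromic, and its axis lies in every $B_j$.
\end{pf}

The next result is the reason for conjugating. Its analogue in $\bbB$ is false, since three given subballs $\bbB_{W_j}$ stay at a fixed distance from one another at every level.

\begin{prop}\label{prop:Helly}
Let $W_1, W_2, W_3$ be indefinite subspaces and let $R > 0$. The following holds for sufficiently divisible $N$. If $B_j$ is a $W_j$-ball of level $N$ for $j = 1,2,3$, and some point of $\bbB'$ is within distance $R$ of all three, then
\begin{enumerate}
\item $B_1 \cap B_2 \cap B_3 \neq \emptyset$;
\item $W_1 \cap W_2 \cap W_3 \neq 0$;
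\item $B_j = B_k$ whenever $W_j = W_k$.
\end{enumerate}
\end{prop}

\begin{pf}
Suppose not. Then for each $m$ there is a counterexample $(B_j^m)_j$ at a level $N_m$ divisible by $m!$. Choose $\gam_m \in \Gam'$ moving a point within distance $R$ of the three balls into a fixed compact set. After passing to a subsequence, $B_j = \gam_m B_j^m$ is independent of $m$, and $\gam_m$ converges to an element $g$ of the compact group $\iota K(3)$. We obtain a contradiction by proving (1)--(3) for $B_1, B_2, B_3$.

For $y \in B_j$, the point $[y, \gam_m] = [\gam_m^{-1} y, 1]$ of $S'$ maps into $\tau X_{W_j}(N_m)$. Thus $[y,g]$ maps into $\tau X_{W_j}(N)$ for every $N$, and so it is fixed by the involution $\rho'_j = \tau \rho_{W_j}$ of $S'$. Therefore $\rho'_j$ preserves the path component $\{[y,g] : y \in \bbB'\}$, and
\[
\rho'_j [y, g] = [r'_j y,\, g]
\]
for a holomorphic involution $r'_j$ of $\bbB'$. The fixed set of $r'_j$ is a subball containing $B_j$. For $\theta_{W_j}$-stable $K$, it maps into the component of the fixed locus in $\tau X_K$ considered above, which has the same dimension as $B_j$. So the fixed set is exactly $B_j$. Since $r'_j$ depends only on $W_j$ and $g$, this proves (3).

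Consider the automorphism
\[
\psi_j = \Int(g) \circ \iota \circ \theta_{W_j} \circ \iota^{-1} \circ \Int(g)^{-1}
\]
of $G'_\bbA$. The equivariance in Theorem \ref{thm:Conj} gives
\[
\rho'_j(s \cdot u) = \rho'_j(s) \cdot \iota \theta_{W_j} \iota^{-1}(u)
\]
for $s \in S'$ and $u \in G'(\bbA)$. For $\gam \in G'(F)$ we have $[\gam y, g] = [y, g] \cdot g^{-1} \gam^{-1} g$, and applying $\rho'_j$ yields
\[
[r'_j \gam y,\, g] = [r'_j y,\, \psi_j(\gam)^{-1} g].
\]
Hence $\psi_j(\gam)$ lies in $G'(F)$ and acts on $\bbB'$ as $r'_j \gam (r'_j)^{-1}$. Fix a finite place $v$ of $F$. The $v$-component of $\psi_j$ is an $F_v$-automorphism of $G'$ preserving the Zariski dense subgroup $G'(F)$, so it is defined over $F$. We again call it $\psi_j$. Its base change along $\nu_1$ acts on the Lie algebra as $\Ad(r'_j)$.

Let $w$ be a word in three letters. Over $F_v$, the single isomorphism $\Int(g) \circ \iota$ carries each $\theta_{W_j}$ to $\psi_j$. We thus have an equality of elements of $F$,
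\[
\tr \big( w(\theta_{W_1}, \theta_{W_2}, \theta_{W_3}) \,\big|\, \Lie G \big) = \tr \big( w(\psi_1, \psi_2, \psi_3) \,\big|\, \Lie G' \big).
\]
The left side has absolute value at most $\dim G$ at $\nu_1$, where $G$ is compact. The right side has absolute value at most $\dim G$ at $\nu_0$, where $G'$ is compact. So both sides are bounded at both places, independently of $w$.

The powers of a loxodromic element have unbounded adjoint traces. Therefore neither $\langle r_{W_1}, r_{W_2}, r_{W_3} \rangle$ acting on $\bbB$ nor $\langle r'_1, r'_2, r'_3 \rangle$ acting on $\bbB'$ contains a loxodromic element. Each group then fixes a point of the corresponding closed ball. A nonpositive line preserved by $r_{W_j}$ lies in $W_j \otimes_E \bbC$, which proves (2). Likewise the closures of the $B_j$ have a common point. If that point is at infinity, a ray tending to it stays a bounded distance from each $B_j$, and Lemma \ref{lem:Coarse} applies. This proves (1).
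\end{pf}

We also need an estimate for short chains of subballs whose constants do not depend on the level.

\begin{lem}\label{lem:Chain}
Let $\calB$ be a finite union of $\Gam'$-orbits of subballs with cocompact stabilizers. There is a constant $c$ with the following property. If $B_1, B_2, B_3 \in \calB$ are not necessarily distinct and $B_2$ meets both $B_1$ and $B_3$, then any $x \in B_1$ and $y \in B_3$ are joined in $B_1 \cup B_2 \cup B_3$ by a path of length at most $3\, \mathrm{dist}(x,y) + c$.
\end{lem}

\begin{pf}
Given $D$, there are only finitely many $\Gam'$-orbits of collections of members of $\calB$ that come within distance $D$ of a common point. Hence there is a $D'$ for which the following hold.
\begin{itemize}
\item[(a)] If $z$ is within distance $D$ of each member of a collection with connected union, then any two points of the union within distance $D$ of $z$ are joined in the union by a path of length at most $D'$.
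\item[(b)] The set of points within distance $D$ of two given disjoint members of $\calB$ has diameter at most $D'$.
\end{itemize}
For (b) we used Lemma \ref{lem:Coarse}.

Choose $\de$ so that each side of a geodesic triangle or quadrilateral in $\bbB'$ is within distance $\de$ of the union of the other sides. Let $A_j$ be the set of points of $[x,y]$ within distance $\de$ of $B_j$. These three closed sets cover $[x,y]$.

If $A_1 \cap A_3 = \emptyset$, there are points $z \in A_1 \cap A_2$ and $z' \in A_2 \cap A_3$. Travel from $x$ to $y$ along geodesics in $B_1$, $B_2$, and $B_3$, using (a) to change balls near $z$ and near $z'$. This gives the bound.

Now suppose $z \in A_1 \cap A_3$. It suffices to pass from $B_1$ to $B_3$ near $z$ by a path of bounded length. If $B_1$ meets $B_3$, use (a). Otherwise, choose $p \in B_1 \cap B_2$ and $p' \in B_2 \cap B_3$. Some point $z'$ of $[p,p'] \subset B_2$ is within distance $\de$ of both $[z,p]$ and $[z,p']$, hence within $2\de$ of both $B_1$ and $B_3$. By (b), the distance from $z$ to $z'$ is uniformly bounded. We can therefore apply (a) to all three balls.
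\end{pf}

\section{A convex cocompact group}\label{sec:Convex}

In this section we prove Theorem \ref{thm:Convex}. We construct the space $Z$, compare its finite covers with those of its conjugate, and then study the geometry of the conjugate.

\medskip

Let $V_0 = E^2$ with the form $\mathrm{diag}(-1-\sqrt{2}, 1)$, and let $\xi = (1,0)$. Let $H_1$ be the group of special unitary automorphisms of $\calO^2$ that are congruent to $1$ modulo $3$ and to $\pm 1$ modulo $5$. Let $H_0$ consist of those congruent to $1$ modulo $15$. Both are closed surface groups, and $[H_1 : H_0] = 2$ by strong approximation.

Choose a finite connected simplicial graph $\Theta$ and a surjection $\pi_1(\Theta) \to H_0$. Triangulate $\Sig = \Theta \times [0,1]$ by adding a diagonal to each square. Its vertex set is $I = I_0 \sqcup I_1$, where $I_j$ is the vertex set of $\Theta \times \{j\}$. Let $\wt{\Sig} \to \Sig$ be the principal $H_1$-cover associated with $\pi_1(\Sig) \to H_0 < H_1$. It has two components $\wt{\Sig}^+$ and $\wt{\Sig}^-$, each with stabilizer $H_0$. Write $\bar{v} \in I$ for the image of a vertex $v$ of $\wt{\Sig}$.

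We apply \S\ref{sec:Prelim} with $n = |I| + 1$, so that
\[
V = V_0 \perp \bigoplus_{i \in I} E e_i
\]
with the $e_i$ orthonormal. Letting $H_1$ fix each $e_i$ makes it a subgroup of $\Gam(3)$. Choose a lift $v_i \in \wt{\Sig}$ of each $i \in I$, and assign to the vertex $v = \eta v_i$, where $\eta \in H_1$, the vector
\[
\xi_v = \eta \xi + e_i.
\]
It is negative, since $h(\xi_v, \xi_v) = -\sqrt{2}$. For a triangle $\sig$ of $\wt{\Sig}$ and for $j = 0,1$, define indefinite subspaces
\[
W_\sig = \sum_{v \in \sig} E \xi_v, \qquad U_j = V_0 + \sum_{i \in I_j} E e_i.
\]
For $\eta \in H_1$ we have $\eta W_\sig = W_{\eta \sig}$ and $\eta U_j = U_j$. The vertices of $\sig$ have distinct images in $I$, so
\begin{equation}\label{eq:Zero}
U_0 \cap W_\sig \cap U_1 = W_\sig \cap V_0 = 0.
\end{equation}
We abbreviate the subscript $W_\sig$ to $\sig$. At deep level the surfaces $X_\sig(N)$ meet only when the triangulation says they should.

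\begin{lem}\label{lem:Meet}
The following holds for sufficiently divisible $N$. If $\sig, \sig'$ are triangles of $\wt{\Sig}$ and $X_\sig(N)$ meets $X_{\sig'}(N)$, then $\sig$ shares a vertex with a translate of $\sig'$ by an element of $H_1 \cap \Gam(N)$.
\end{lem}

\begin{pf}
The group $H_1$ normalizes $\Gam(N)$ and has finitely many orbits of triangles. It is therefore enough to fix $\sig$ and $\sig'$ and treat the pairs $(\sig, \eta \sig')$ uniformly in $\eta \in H_1$. The set
\[
\Omega = \{ \de \in \Gam(3) : \bbB_\sig \cap \de \bbB_{\sig'} \neq \emptyset \}
\]
is a finite union of double cosets $\Gam_\sig \de \Gam_{\sig'}$. If $X_\sig(N)$ meets $X_{\eta \sig'}(N)$, then $\eta \equiv \de \pmod N$ for some $\de \in \Omega$. Call a double coset \emph{persistent} if, for every level, it contains an element congruent at that level to an element of $H_1$. For sufficiently divisible $N$ only persistent double cosets occur.

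For $x \in W_\sig^\perp$ and $y \in W_{\sig'}^\perp$, the number $h(\de y, x)$ depends only on the double coset of $\de$. For $u \in V_0$ put
\[
s(u) = u - \sum_{v \in \sig} h(u, \xi_v)\, e_{\bar{v}} \in W_\sig^\perp,
\]
and define $s'(u) \in W_{\sig'}^\perp$ in the same way. Both maps preserve integrality. There is a unique endomorphism $\kappa$ of $V_0$, which we extend by the identity on $V_0^\perp$, such that
\[
h(\kappa s'(u'), s(u)) = h(\de s'(u'), s(u)) \quad \text{for all } u, u' \in V_0.
\]
Indeed, the left side is $h(\kappa u', u) + h(s'(u') - u', s(u) - u)$. Since $h$ is unimodular on $\calO^2$, this also shows that $\kappa$ is integral, and that $\kappa \equiv \eta \pmod N$ whenever $\de \equiv \eta \pmod N$ with $\eta \in H_1$. Moreover, $\kappa$ depends only on the double coset.

Suppose the double coset is persistent. Then $\kappa$ is congruent to an element of $H_1$ at every level, so $\kappa \in H_1$. Also
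\[
h(\kappa y, x) = h(\de y, x) \quad \text{for all } x \in W_\sig^\perp,\ y \in W_{\sig'}^\perp,
\]
since for integral $x, y$ the two sides are congruent at every level. Thus $x + \kappa y$ and $x + \de y$ have the same norm. That norm is nonnegative, because $x + \de y$ is orthogonal to a negative line in $\bbB_\sig \cap \de \bbB_{\sig'}$. It follows that
\[
\big( W_\sig^\perp + \kappa W_{\sig'}^\perp \big)^\perp = W_\sig \cap W_{\kappa \sig'}
\]
contains a negative vector $z$.

Write $z$ as a combination of the $\xi_v$ with nonzero coefficients, first over a face $f$ of $\sig$ and then over a face $f'$ of $\kappa \sig'$. Comparing the coefficients of the $e_i$ shows that $f$ and $f'$ have the same image in $\Sig$, say $f' = \eta' f$ with $\eta' \in H_1$, and then that $\eta' z = z$. Since $H_1$ acts freely on $\bbB$, we get $\eta' = 1$. So $\sig$ shares a vertex with $\kappa \sig' = (\kappa \eta^{-1}) \eta \sig'$, and $\kappa \eta^{-1} \in H_1 \cap \Gam(N)$.
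\end{pf}

We now fix our constants. Let $c$ be given by Lemma \ref{lem:Chain} for the family of all $U_0$-balls, $U_1$-balls, and $W_\sig$-balls of level $3$. The local-to-global principle for quasigeodesics \cite[Ch.\ 3, Thm.\ 1.4]{CDP} gives $R, \lambda \ge 1$ with the following property. If every subpath of length at most $R$ of a path in $\bbB'$ has length at most $3\ell + c$, where $\ell$ is the distance between its endpoints, then every subpath has length at most $\lambda \ell + \lambda$. Increase $R$ so that $R \ge \lambda$.

Choose $N$ divisible by $15$ so that Lemma \ref{lem:Meet} holds, and so that Proposition \ref{prop:Helly} holds with this $R$ for the following triples:
\begin{itemize}
\item $(U_j, U_j, U_j)$ for $j = 0,1$;
\item $(W, W_\sig, W')$, where each of $W, W'$ is $U_0$, $U_1$, or some $W_{\sig'}$ with $\sig'$ sharing a vertex with $\sig$.
\end{itemize}
This is possible because the triples fall into finitely many $H_1$-orbits, and $H_1$ acts on $X(N)$, hence isometrically on $\tau X(N)$. From now on all $W$-balls have level $N$.

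\medskip

For $j = 0,1$, set
\[
M_j = H_j \Gam(N) \backslash \bbB, \qquad C_j = H_j \backslash \bbB_{V_0},
\]
and let $T_j \subset M_j$ be the image of $\bbB_{U_j}$. Since $H_1 \cap \Gam(N) \le H_0$, the map $M_0 \to M_1$ is an \'etale double cover, and its pullback to $C_1$ is $C_0$. Let $Y \subset M_0$ be the union of the images of the $\bbB_\sig$ with $\sig \subset \wt{\Sig}^+$. The deck involution takes $Y$ to the corresponding union for $\wt{\Sig}^-$, which is disjoint from $Y$ by Lemma \ref{lem:Meet}. Hence $Y$ also embeds in $M_1$.

Let $Z$ be the topological space obtained by gluing the projective algebraic sets
\[
T_0 \cup Y \subset M_0 \qquad \text{and} \qquad Y \cup T_1 \subset M_1
\]
along $Y$. Let $Z'$ be obtained by gluing their conjugates along $\tau Y$. These are connected finite complexes. There are two maps from $C_0$ to $Z$,
\[
\al_0 : C_0 \to T_0 \subset Z, \qquad \al_1 : C_0 \to C_1 \to T_1 \subset Z,
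\]
and their conjugates are maps $\al'_0, \al'_1 : \tau C_0 \to Z'$.

\begin{lem}\label{lem:Covers}
For every homomorphism from $\pi_1(Z')$ to a finite group $Q$, the two homomorphisms $\pi_1(\tau C_0) \to Q$ induced by $\al'_0$ and $\al'_1$ are conjugate.
\end{lem}

\begin{pf}
We first show that $\al_0$ and $\al_1$ induce conjugate homomorphisms $\pi_1(C_0) \to \pi_1(Z)$. Send each vertex $v$ of $\wt{\Sig}^+$ to the line spanned by $\xi_v$. Since subballs are contractible, this extends to an $H_0$-equivariant map $\wt{\Sig}^+ \to \bbB$ taking each simplex into the subball spanned by its vertices. It descends to a map $f : \Theta \times [0,1] \to Y$.

Let $\wt{\Theta}$ be the $H_0$-cover of $\Theta$. Choose an equivariant map $\wt{\Theta} \to \bbB_{V_0}$, and let $b : \Theta \to C_0$ be the induced map. The lift of $f$ takes $\wt{\Theta} \times \{j\}$ into the convex set $\bbB_{U_j}$, which contains $\bbB_{V_0}$. The geodesic homotopy therefore shows that $f|_{\Theta \times \{j\}}$ is homotopic to $\al_j \circ b$ in $T_j$. Consequently $\al_0 \circ b$ and $\al_1 \circ b$ are homotopic in $Z$. As $b$ is surjective on fundamental groups, the claim follows.

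A principal $Q$-cover of $Z'$ consists of principal $Q$-covers of $\tau(T_0 \cup Y)$ and $\tau(Y \cup T_1)$ and an isomorphism between their restrictions to $\tau Y$. By the Riemann existence theorem \cite[Exp.\ XII, Thm.\ 5.1]{SGA}, these data are algebraic. Applying $\tau^{-1}$ gives a principal $Q$-cover of $Z$. By the claim, its pullbacks under $\al_0$ and $\al_1$ are isomorphic, and any such isomorphism is algebraic. Applying $\tau$ shows that the original cover has isomorphic pullbacks under $\al'_0$ and $\al'_1$. This is the assertion of the lemma.
\end{pf}

We turn to the geometry of $Z'$. Let $\Lam = \pi_1(\tau M_1) \le \Gam'$, and let $\Lam_0 = \pi_1(\tau M_0)$, a subgroup of index two. The group $\Lam$ acts freely and cocompactly on the possibly disconnected space
\[
\wt{Z} = Z' \times_{\tau M_1} \bbB',
\]
and the projection $\phi : \wt{Z} \to \bbB'$ is equivariant.

Here is an explicit description of $\wt{Z}$. Let $\wt{T}_j \subset \bbB'$ be the union of the $U_j$-balls, and let $\wt{Y}^\pm$ be the union of the $W_\sig$-balls with $\sig \subset \wt{\Sig}^\pm$. The sets $\wt{Y}^+$ and $\wt{Y}^-$ are disjoint. Then $\wt{Z}$ is obtained from
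\[
\wt{Y}^+ \cup \wt{Y}^- \cup \wt{T}_1 \subset \bbB'
\]
by attaching two copies of $\wt{T}_0$, one along $\wt{T}_0 \cap \wt{Y}^+$ and the other along $\wt{T}_0 \cap \wt{Y}^-$. Elements of $\Lam \smallsetminus \Lam_0$ interchange the two copies.

Thus $\wt{Z}$ is a locally finite union of balls, which we call \emph{pieces}. The $W_\sig$-balls are the \emph{inner} pieces. The $U_1$-balls and the copies of the $U_0$-balls are the \emph{end} pieces. Two inner pieces are always glued along the whole intersection of their images. So are an inner piece and an end piece, provided they meet in $\wt{Z}$. Give each component of $\wt{Z}$ the induced path metric.

The next lemma is a combination theorem in the spirit of Gitik \cite{Gitik} and Baker and Cooper \cite{BakerCooper}, with Proposition \ref{prop:Helly} supplying the separation between the pieces.

\begin{lem}\label{lem:QI}
If $x, y$ lie in the same component of $\wt{Z}$, then
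\[
\mathrm{dist}(\phi x, \phi y) \le \mathrm{dist}_{\wt{Z}}(x,y) \le \lambda\, \mathrm{dist}(\phi x, \phi y) + \lambda.
\]
Distinct end pieces in the same component have disjoint images in $\bbB'$.
\end{lem}

\begin{pf}
We begin with the following claim.

\smallskip
\noindent $(*)$ \emph{Suppose an inner piece $B$ meets pieces $A$ and $A'$, and some point of $\bbB'$ is within distance $R$ of all three images. Then $A$ meets $A'$. If $A$ and $A'$ are end pieces, then $A = A'$.}
\smallskip

Say $B$ is a $W_\sig$-ball. Conjugation preserves intersections of subvarieties, so by Lemma \ref{lem:Meet} any inner piece meeting $B$ is a $W_{\sig'}$-ball for some $\sig'$ sharing a vertex with $\sig$. Hence Proposition \ref{prop:Helly} applies. By its first conclusion the three images have a common point, and the point of $B$ above it lies in both $A$ and $A'$. Suppose $A$ and $A'$ are end pieces. By the second conclusion and \eqref{eq:Zero}, they are $U_j$-balls for the same $j$. By the third, their images are equal. If $j = 0$, both lie in the copy of $\wt{T}_0$ attached to whichever of $\wt{Y}^\pm$ contains $B$. So $A = A'$, proving $(*)$.

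Next, distinct end pieces are disjoint in $\wt{Z}$. If two end pieces meet at a point of an inner piece, they are equal by $(*)$. If they meet elsewhere, they lie in the same copy of some $\wt{T}_j$, and they are equal by Proposition \ref{prop:Helly}(3).

Now let $x \in A$ and $y \in A'$ be points of pieces with $\mathrm{dist}_{\wt{Z}}(x,y) \le R$. A shortest path from $x$ to $y$ gives a chain of pieces $A = A_1, \dots, A_m = A'$ in which consecutive pieces meet and every image is within distance $R$ of $\phi(x)$. Take such a chain with $m$ minimal. By $(*)$, none of $A_2, \dots, A_{m-1}$ is inner. No two consecutive pieces are end pieces. Therefore $m \le 3$, and $m = 1$ if both $A$ and $A'$ are end pieces. In particular, distinct end pieces are more than $R$ apart.

When $m = 2$ at least one of the pieces is inner, and when $m = 3$ both $A_1$ and $A_3$ are inner. In every case $\phi$ is injective on the union of the chain, so paths in the union of the images lift. Lemma \ref{lem:Chain} gives
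\[
\mathrm{dist}_{\wt{Z}}(x,y) \le 3\, \mathrm{dist}(\phi x, \phi y) + c.
\]
Since $\phi$ preserves lengths, the image of any geodesic of $\wt{Z}$ satisfies the hypothesis of the local-to-global principle. This proves the inequalities in the lemma.

Finally, two end pieces in one component whose images meet are at distance at most $\lambda \le R$ in $\wt{Z}$, so they are equal.
\end{pf}

\begin{proof}[Proof of Theorem \ref{thm:Convex}]
The lattice $\Lam \le \Gam'$ is torsion-free and residually a finite $3$-group. Let $P < \Lam$ be the stabilizer of a component $\wt{Z}_0$ of $\wt{Z}$. Equivalently, $P$ is the image of $\pi_1(Z')$ in $\Lam$. It acts properly and cocompactly on $\wt{Z}_0$. By Lemma \ref{lem:QI} its orbit map to $\bbB'$ is a quasi-isometric embedding, so $P$ is convex cocompact.

The stabilizer of $V_0$ in $H_1 \Gam(N)$ is $H_1$, because an element of $\Gam(N)$ stabilizing $V_0$ is trivial on $V_0^\perp$. Hence $C_1 \to M_1$ is the normalization of its image, and the same holds for $\tau C_1 \to \tau M_1$. It follows that $\pi_1(\tau C_1)$ is the full stabilizer in $\Lam$ of a $V_0$-ball. A real geodesic lies in a unique one-dimensional subball, so this stabilizer contains every root in $\Lam$ of each of its nontrivial elements. Its intersection with $\Lam_0$ is the index two subgroup $\pi_1(\tau C_0)$. Taking the primitive root of any element outside that subgroup, we find
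\[
d_0 \in \pi_1(\tau C_1) \smallsetminus \Lam_0
\]
that is not a proper power in $\Lam$.

Let $d \in P$ be represented by the image of the loop $d_0$ under $\tau C_1 \to \tau T_1 \subset Z'$. Let $a \in P$ be represented by the image of the loop $d_0^2 \in \pi_1(\tau C_0)$ under $\al'_0$. In $\Lam$, the elements $d$ and $a$ are conjugate to $d_0$ and $d_0^2$, respectively. This proves (2) and shows that $d$ is not a proper power. The image of $d_0^2$ under $\al'_1$ represents $d^2$, so (3) follows from Lemma \ref{lem:Covers}.

It remains to show that $a$ is not a proper power in $P$. We have $a = e^2$, where $e \in \Lam \smallsetminus \Lam_0$ is conjugate to $d_0$ and generates the centralizer of $a$ in $\Lam$. So we must show that $e \notin P$. The element $a$ is represented by a loop in $\tau T_0$, and end pieces are disjoint, so $a$ stabilizes an end piece $A \subset \wt{Z}_0$ in one of the two copies of $\wt{T}_0$. The piece $eA$ lies in the other copy, and both images contain the axis of $a$. By Lemma \ref{lem:QI}, the pieces $A$ and $eA$ lie in different components of $\wt{Z}$. Thus $e \notin P$.
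\end{proof}

\section{A family of examples}\label{sec:Ex}

Let $P$, $a$, and $d$ be as in Theorem \ref{thm:Convex}. For $k \ge 1$, define
\begin{align*}
L &= \big\langle\, P,\, t \ \big|\ t d t^{-1} = a \,\big\rangle, \\
\Del_k &= \big\langle\, L,\, x,\, y \ \big|\ [x,y] = a^{2^k} \,\big\rangle.
\end{align*}
Thus $\Del_k$ is the amalgam of $L$ and the free group $\Phi = \langle x, y \rangle$ over an infinite cyclic group. We will use that, in a torsion-free hyperbolic group, a nontrivial element that is not a proper power generates its own centralizer, and that this subgroup is malnormal.

\begin{lem}\label{lem:Hyp}
The groups $L$ and $\Del_k$ are torsion-free and hyperbolic.
\end{lem}

\begin{pf}
The group $P$ is torsion-free and hyperbolic, and $\langle a \rangle$ and $\langle d \rangle$ are malnormal in it. The translation length of $a$ on the ball is twice that of $d$, so $a$ is not conjugate to $d^{\pm 1}$. Hence every conjugate of $\langle a \rangle$ in $P$ meets $\langle d \rangle$ trivially. An HNN extension of a hyperbolic group along such a pair of cyclic subgroups is hyperbolic. So is an amalgam of hyperbolic groups over a cyclic subgroup that is malnormal in one factor; see \cite{BestvinaFeighn, KM} for both statements. Since $[x,y]$ is not a proper power in $\Phi$, both $L$ and $\Del_k$ are hyperbolic. They are torsion-free because the vertex groups are.
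\end{pf}

\begin{lem}\label{lem:SamePro}
The elements $a$ and $a^2$ are conjugate in every finite quotient of $L$, and the groups $\Del_k$ have isomorphic profinite completions.
\end{lem}

\begin{pf}
In a finite quotient of $L$, the element $a$ is conjugate to $d^2$ by Theorem \ref{thm:Convex}(3), and $t d^2 t^{-1} = a^2$. This proves the first assertion. For a finite group $Q$ we have
\[
|\Hom(\Del_k, Q)| = \sum_{f \in \Hom(L, Q)} \big| \{ (u,v) \in Q^2 : [u,v] = f(a)^{2^k} \} \big|.
\]
Each $f(a)^{2^k}$ is conjugate to $f(a)$, so this number is independent of $k$. By induction on $|Q|$, so is the number of surjections $\Del_k \to Q$. Finitely generated groups with the same finite quotients have isomorphic profinite completions \cite{DFPR}.
\end{pf}

\begin{lem}\label{lem:RF}
Each $\Del_k$ is residually finite.
\end{lem}

\begin{pf}
Let $J = \langle x, y, z \mid [x,y] = z^{2^k} \rangle$. It is torsion-free and hyperbolic by the argument in Lemma \ref{lem:Hyp}. In the Bass--Serre tree for $J$ as an amalgam of $\Phi$ and $\langle z \rangle$, the element $z$ fixes exactly one vertex. So its centralizer is $\langle z \rangle$.

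Regard $\Del_k$ as the fundamental group of a graph of groups with vertex groups $P$ and $J$. There is a loop at $P$ identifying $d$ with $a$, and an edge identifying $a$ with $z$. Let $w \in \Del_k$ be nontrivial, and write it in reduced form. That this expression is reduced and nontrivial amounts to finitely many conditions on elements $g$ of the vertex groups. Each has the form $g \neq 1$ or $g \notin \langle u \rangle$, where $u \in \{a, d, z\}$ lies in the same vertex group as $g$. In the second case $[g,u] \neq 1$, and the condition persists in any quotient in which $[g,u]$ survives. So there are finite sets $\Omega_P \subset P$ and $\Omega_J \subset J$ of nontrivial elements whose survival preserves all the conditions.

The group $J$ is hyperbolic relative to $\langle z \rangle$. By the Dehn filling theorem \cite[Thm.\ 1.1]{Osin} (see also \cite{GrovesManning}), for all sufficiently large $q$ the elements of $\Omega_J$ survive in
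\[
J_q = J / \langle\!\langle z^q \rangle\!\rangle,
\]
and $z$ has order exactly $q$ there. If $q$ is odd, choose $m$ with $2^k m \equiv 1 \pmod q$. Then $z = [x,y]^m$ in $J_q$, and eliminating $z$ gives
\[
J_q \cong \langle x, y \mid [x,y]^q \rangle.
\]
This is a Fuchsian group, so it is residually finite.

Since $P$ is residually a finite $3$-group and $a$ has infinite order, there is a finite $3$-group quotient $\bar{P}$ in which $\Omega_P$ survives and the order $q$ of $a$ is large enough for the previous paragraph. In $\bar{P}$ the element $a$ is conjugate to $d^2$, which has the same order as $d$. So $d$ also has order $q$.

The quotients $\bar{P}$ and $J_q$ therefore form a graph of groups with edge groups $\bbZ / q$. The group $\Del_k$ maps onto its fundamental group, and the image of $w$ is reduced and nontrivial. That fundamental group is an amalgam of a virtually free group and $J_q$ over a finite subgroup, hence it is residually finite \cite{Baumslag}. Thus $w$ survives in a finite quotient of $\Del_k$.
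\end{pf}

As $L$ is a subgroup of $\Del_1$, these three lemmas prove Theorem \ref{thm:Square}. Together with the next one, they prove Theorem \ref{thm:Main}.

\begin{lem}\label{lem:Distinct}
The groups $\Del_k$ lie in infinitely many quasi-isometry classes.
\end{lem}

\begin{pf}
For a one-ended hyperbolic group $D$, let $\mu(D)$ be the supremum of the number of components of $\partial D \smallsetminus \{p, p'\}$ over pairs of points $p, p'$. This is finite. Indeed, $\partial D$ has no global cut point \cite{Swarup}, every point has finite valence, and the points of valence at least three fall into finitely many orbits \cite[\S 5]{Bowditch}. Let $\mu_k$ be the maximum of $\mu$ over the one-ended factors in the Grushko decomposition of $\Del_k$. The set of quasi-isometry types of these factors is a quasi-isometry invariant of $\Del_k$ \cite[Thm.\ 0.4]{PW}, hence so is $\mu_k$. It suffices to show that there is such a factor and that $\mu_k \ge 2^k$.

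Put $u = [x,y] = a^{2^k}$, and consider the Bass--Serre tree of $\Del_k = L *_{\langle u \rangle} \Phi$. The groups
\[
\Phi_i = a^i \Phi a^{-i}, \qquad 0 \le i < 2^k,
\]
stabilize distinct neighbors of the vertex fixed by $L$. Each of the corresponding edges has stabilizer $\langle u \rangle$. For $i \neq 0$, the subgroup $\langle \Phi_0, \Phi_i \rangle = \Phi_0 *_{\langle u \rangle} \Phi_i$ is a closed surface group of genus two, so it lies in a conjugate of a one-ended Grushko factor. All these subgroups contain $u$, so a single such conjugate $D$ contains every $\Phi_i$.

Let $u^{\pm\infty} \in \partial \Del_k$ be the fixed points of $u$. Each edge with stabilizer $\langle u \rangle$ partitions $\partial \Del_k \smallsetminus \{u^{\pm\infty}\}$ into two open sets, one for each side of the edge. Apart from $u^{\pm\infty}$, the limit set of a vertex group lies in the set for its side \cite[\S 1]{Bowditch}. The limit sets of the $\Phi_i$ are infinite and lie in $\partial D$. Hence $\partial D \smallsetminus \{u^{\pm\infty}\}$ has at least $2^k$ components.
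\end{pf}

\begin{rem}
The element $a$ has odd order in every finite quotient of $L$, so the quasiconvex subgroup $\langle a^2 \rangle$ is not separable. Agol, Groves, and Manning \cite{AGM} proved that if all hyperbolic groups were residually finite, then all their quasiconvex subgroups would be separable. Theorem \ref{thm:Square} therefore gives another proof that some hyperbolic group is not residually finite, as shown in \cite{OpenAI}.
\end{rem}

\begin{rem}
Unlike the examples in \cite{Stover}, the groups $\Del_k$ are not lattices. We do not know whether infinitely many lattices in $\PU(n,1)$, or infinitely many linear hyperbolic groups, can be pairwise nonisomorphic and have the same profinite completion.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AGM} I.~Agol, D.~Groves, and J.~F.~Manning, \emph{Residual finiteness, QCERF and fillings of hyperbolic groups}, Geom. Topol. 13 (2009).

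\bibitem{Aka} M.~Aka, \emph{Arithmetic groups with isomorphic finite quotients}, J. Algebra 352 (2012).

\bibitem{BakerCooper} M.~Baker and D.~Cooper, \emph{A combination theorem for convex hyperbolic manifolds, with applications to surfaces in $3$-manifolds}, J. Topol. 1 (2008).

\bibitem{Baumslag} G.~Baumslag, \emph{On the residual finiteness of generalised free products of nilpotent groups}, Trans. Amer. Math. Soc. 106 (1963).

\bibitem{BestvinaFeighn} M.~Bestvina and M.~Feighn, \emph{A combination theorem for negatively curved groups}, J. Differential Geom. 35 (1992); addendum and correction, 43 (1996).

\bibitem{Bowditch} B.~H.~Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups}, Acta Math. 180 (1998).

\bibitem{Bridson} M.~R.~Bridson, \emph{The strong profinite genus of a finitely presented group can be infinite}, J. Eur. Math. Soc. 18 (2016).

\bibitem{CDP} M.~Coornaert, T.~Delzant, and A.~Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

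\bibitem{DFPR} J.~D.~Dixon, E.~W.~Formanek, J.~C.~Poland, and L.~Ribes, \emph{Profinite completions and isomorphic finite quotients}, J. Pure Appl. Algebra 23 (1982).

\bibitem{Gitik} R.~Gitik, \emph{Ping-pong on negatively curved groups}, J. Algebra 217 (1999).

\bibitem{SGA} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{GrovesManning} D.~Groves and J.~F.~Manning, \emph{Dehn filling in relatively hyperbolic groups}, Israel J. Math. 168 (2008).

\bibitem{GPS} F.~J.~Grunewald, P.~F.~Pickel, and D.~Segal, \emph{Polycyclic groups with isomorphic finite quotients}, Ann. of Math. 111 (1980).

\bibitem{Higman} G.~Higman, \emph{A finitely generated infinite simple group}, J. London Math. Soc. 26 (1951).

\bibitem{Hou} Y.~Hou, \emph{Cubical residual complexes and profinite rigidity of real hyperbolic lattices}, arXiv:2609.16020.

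\bibitem{KapovichWise} I.~Kapovich and D.~T.~Wise, \emph{The equivalence of some residual properties of word-hyperbolic groups}, J. Algebra 223 (2000).

\bibitem{KM} O.~Kharlampovich and A.~Myasnikov, \emph{Hyperbolic groups and free constructions}, Trans. Amer. Math. Soc. 350 (1998).

\bibitem{Liu} Y.~Liu, \emph{Finite-volume hyperbolic $3$-manifolds are almost determined by finite quotient groups}, Invent. Math. 231 (2023).

\bibitem{Milne} J.~S.~Milne, \emph{The action of an automorphism of $\bbC$ on a Shimura variety and its special points}, in Arithmetic and Geometry I, Progr. Math. 35, Birkh\"auser, 1983.

\bibitem{MilneSuh} J.~S.~Milne and J.~Suh, \emph{Nonhomeomorphic conjugates of connected Shimura varieties}, Amer. J. Math. 132 (2010).

\bibitem{OpenAI} OpenAI, \emph{A torsion-free hyperbolic group that is not residually finite}, preprint (2026), \texttt{github.com/openai/math}.

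\bibitem{Osin} D.~V.~Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007).

\bibitem{PW} P.~Papasoglu and K.~Whyte, \emph{Quasi-isometries between groups with infinitely many ends}, Comment. Math. Helv. 77 (2002).

\bibitem{ReidStA} A.~W.~Reid, \emph{Profinite properties of discrete groups}, in Groups St Andrews 2013, London Math. Soc. Lecture Note Ser. 422, 2015.

\bibitem{ReidICM} A.~W.~Reid, \emph{Profinite rigidity}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro, 2018.

\bibitem{Serre} J.-P.~Serre, \emph{Exemples de vari\'et\'es projectives conjugu\'ees non hom\'eomorphes}, C. R. Acad. Sci. Paris 258 (1964).

\bibitem{Stover} M.~Stover, \emph{Lattices in $\PU(n,1)$ that are not profinitely rigid}, Proc. Amer. Math. Soc. 147 (2019); arXiv:1808.07344.

\bibitem{Swarup} G.~A.~Swarup, \emph{On the cut point conjecture}, Electron. Res. Announc. Amer. Math. Soc. 2 (1996).

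\bibitem{Vankov} V.~Vankov, \emph{Large profinite genus and extensions in Bestvina--Brady groups}, arXiv:2610.32775.

\bibitem{Xu} X.~Xu, \emph{Profinite rigidity in lattices of $\PSL(2,\bbC)$}, arXiv:2608.07350.

\end{thebibliography}

\end{document}
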